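\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\l{\lambda}
\def\eps{\epsilon}
\def\Qbar{\overline{\Q}}
\def\Qur{\Q_p^{\mathrm{ur}}}
\def\Qd{\Q_{(d)}^{\mathrm{ab}}}
\def\cF{\mathcal F}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Generalized Legendre curves and their isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}

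\begin{abstract}
We study isogenies between the primitive parts of the Jacobians of the curves $y^N=x^i(1-x)^j(1-\l x)^k$. For every family with infinite monodromy and $N$ larger than an absolute constant, we prove that only finitely many pairs of fibers of bounded degree are isogenous, apart from the pairs on finitely many algebraic correspondences. The same holds over the maximal abelian extension of any number field. We deduce a uniform isogeny theorem for these families, and a theorem on the linear independence over $\Qbar$ of the values of a Gauss hypergeometric function. The proof is local at one prime.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{generalized Legendre curves} are the cyclic covers
\[
C_\l^{[N;i,j,k]}:\quad y^N=x^i(1-x)^j(1-\l x)^k,\qquad \l\in Y:=\PP^1\setminus\{0,1,\infty\}.
\]
Throughout, $1\le i,j,k<N$, $\gcd(N,i,j,k)=1$ and $N\nmid i+j+k$. We write $J_\l$ for the primitive part of the Jacobian, an abelian variety of dimension $\varphi(N)$. Its periods are Gauss hypergeometric functions of $\l$, and every hyperbolic triangle group is the projective monodromy group of one of these functions \cite{Wolfart,Archinard}. We always assume that the monodromy is infinite, since otherwise the family $J_\l$ is isotrivial. Homomorphisms of abelian varieties are taken over an algebraically closed field.

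Deines, Fuselier, Long, Swisher and Tu \cite{DFLST} studied the endomorphisms of $J_\l$ for $N=3,4,6$ by comparing its periods with its Galois representations. For these $N$ the monodromy is arithmetic, and Hecke correspondences give infinitely many families of isogenies between different fibers. Each isogeny produces a relation between values of hypergeometric functions, over $\C$ and over finite fields. For large $N$ the monodromy is not arithmetic, and one expects the isogeny class of $J_\l$ nearly to determine $\l$.

Call an irreducible curve $Z\subset Y\times Y$ a \emph{transformation curve} if it dominates both factors and $J_\l$ is isogenous to $J_\mu$ at its generic point $(\l,\mu)$. The diagonal is an example. Let $\Q_{(d)}$ be the compositum of all number fields of degree at most $d$, and let $\Qd$ be its maximal abelian extension. Our main result is the following.

\begin{theorem}\label{thm:main}
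There is an absolute constant $N_0$ such that every family with $N\ge N_0$ has only finitely many transformation curves and has the following property. For each $d$, only finitely many pairs $(\l,\mu)\in Y(\Qd)^2$ outside these curves satisfy $\Hom(J_\l,J_\mu)\ne0$.
\end{theorem}

An isogeny at the generic point of a curve specializes to every point, so we obtain a uniform isogeny theorem.

\begin{corollary}\label{cor:uniform}
For $N\ge N_0$ and $d\ge1$ there is a constant $C$ with the following property. Any two isogenous fibers with parameters in $\Qd$, in particular with parameters of degree at most $d$, are connected by an isogeny of degree at most $C$. Each isogeny class contains at most $C$ such fibers.
\end{corollary}

For elliptic curves over $\Q$, the bound on the degree is Mazur's theorem \cite{Mazur}. Unlike Merel's theorem on torsion \cite{Merel}, it has to our knowledge not been extended to all number fields of bounded degree; see \cite{LaV} for the difficulty caused by complex multiplication (CM).

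Theorem \ref{thm:main} is also a case of the Zilber--Pink conjecture. For fixed $\l$, the finiteness of the set of $\mu$ follows from a theorem of Orr \cite{Orr1}, without uniformity in $\l$. When both fibers vary, the results we know of concern points on a fixed curve in a product of moduli spaces \cite{HP,Orr2,Papas}. Here $(\l,\mu)$ ranges over a surface. The conjecture predicts that Theorem \ref{thm:main} holds with $\Qbar$ in place of $\Qd$. We do not prove this, but we need only restrict the ramification at a single prime.

\begin{theorem}\label{thm:local}
There is an absolute constant $M_0$ with the following property. Let $p\nmid N$ be a prime whose order modulo $N$ exceeds $M_0$. Let $K\subset\Qbar_p$ be a Galois extension of $\Qur$ whose group is a $p$-adic Lie group, possibly finite. Then only finitely many $J_\l$ with $\l\in Y(K)$ have CM, and only finitely many pairs $(\l,\mu)\in Y(K)^2$ outside the transformation curves satisfy $\Hom(J_\l,J_\mu)\neq0$.
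\end{theorem}

To prove Theorem \ref{thm:local}, we take five Galois conjugates of a fiber and use crystalline cohomology to move their Hodge lines into a single plane. The cross-ratios of the five lines are isogeny invariants, and their number grows with $N$. For points of bounded ramification we conjugate by powers of Frobenius. For deeply ramified points we conjugate by elements of inertia. Either way the invariants are analytic on an affinoid, where an Ax--Schanuel theorem leads to finiteness.

Several of these ideas have precedents. Invariants made from Frobenius translates of the Hodge line are Buium's isogeny covariant forms \cite{Buium}; see \cite{BM} for several Frobenius lifts. Lawrence and Venkatesh \cite{LV} use primes of large residue degree to make the centralizer of Frobenius small. Dogra \cite{Dogra} applies the Ax--Schanuel theorem of \cite{BCFN} to $p$-adic unlikely intersections, and Dogra and Saha \cite{DS} combine Ax--Schanuel with arithmetic jets to treat points of bounded ramification on subvarieties of abelian varieties.

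In \S\ref{sec:values} we apply Theorem \ref{thm:main} to classical and Gaussian hypergeometric functions, and in \S\ref{sec:triangle} we specialize to triangle groups. For example, if $m$ is large, then $1$ and the numbers
\[
{}_2F_1\Bigl(\frac1{12}-\frac1{2m},\ \frac1{12}+\frac1{2m};\ \frac23;\ \l\Bigr),\qquad \l\in\Q,\quad 0<|\l|<1,
\]
are linearly independent over $\Qbar$ once finitely many $\l$ are omitted.

\section{Preliminaries}

\subsection{Notation}
Let $\zeta$ be a primitive $N$th root of unity, $E=\Q(\zeta)$ and $U=(\Z/N\Z)^\times$. The map $(x,y)\mapsto(x,\zeta^{-1}y)$ induces an automorphism $[\zeta]$ of the Jacobian. The variety $J_\l$ is the identity component of the kernel of $\Phi_N([\zeta])$, where $\Phi_N$ is the cyclotomic polynomial, so $\Z[\zeta]$ acts on it. When a prime $p$ is given we fix an isomorphism of fields $\C_p\simeq\C$. The Schwarzian derivative of $w$ with respect to $\l$ is written $\{w,\l\}$.

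\subsection{Differentials and monodromy}\label{ss:monodromy}
The facts below are classical; see \cite{Wolfart,Archinard} and \cite[\S2]{DFLST}. We have
\[
H^1_{dR}(J_\l)=\bigoplus_{n\in U}L_n,
\]
where $[\zeta]^*$ acts on $L_n$ by $\zeta^n$. Each $L_n$ is a rank two bundle with connection on $Y$, defined over $\Q$. Its subbundle $V_n$ of holomorphic forms has rank
\[
\dim V_n=\Bigl\langle\frac{ni}N\Bigr\rangle+\Bigl\langle\frac{nj}N\Bigr\rangle+\Bigl\langle\frac{nk}N\Bigr\rangle-\Bigl\langle\frac{n(i+j+k)}N\Bigr\rangle,
\]
where $\langle\cdot\rangle$ is the fractional part. Put
\[
S=\{n\in U:\dim V_n=1\}.
\]
The monodromy representations of the $L_n$ are irreducible and Galois conjugate to each other, and their determinants have finite order. The ratios of the eigenvalues of local monodromy at $0,1,\infty$ are $e^{\pm2\pi\sqrt{-1}\,ns/N}$, with $s=i+j$, $j+k$, $i+k$ respectively. Since the monodromy is infinite, it is Zariski dense in $\PGL_2$, and $S$ is not empty.

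For $n\in S$, let $w_n(\l)\in\PP^1$ be the position of $V_n$ in a horizontal frame of $L_n$. It is the Schwarz map of a hypergeometric equation. If $\theta_0,\theta_1,\theta_\infty$ are the exponent differences of this equation, then
\begin{equation}\label{eq:schwarz}
\Theta_n:=\{w_n,\l\}=\frac{1-\theta_0^2}{2\l^2}+\frac{1-\theta_1^2}{2(1-\l)^2}+\frac{1-\theta_0^2-\theta_1^2+\theta_\infty^2}{2\l(1-\l)} .
\end{equation}
Thus $\Theta_n$ determines $n(i+j)$, $n(j+k)$ and $n(i+k)$ modulo $N$, each up to sign. These three residues determine $2n$ modulo $N$. Hence at most $16$ values of $n$ have the same $\Theta_n$.

\begin{lemma}\label{lem:density}
There is an absolute constant $\delta>0$ such that $|S|\ge\delta\varphi(N)$.
\end{lemma}

\begin{proof}
Put $\alpha=(i,j,k)/N\in(\R/\Z)^3$, and let $m_\alpha$ be the uniform probability measure on $\{n\alpha:n\in U\}$. Then $|S|/\varphi(N)=m_\alpha(O)$, where $O$ is the open set of points of $(0,1)^3$ whose coordinates have sum strictly between $1$ and $2$. Suppose that $0<m_{\alpha_\nu}(O)\to0$ for a sequence $\alpha_\nu$.

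After passing to a subsequence, for every character $\chi$ of $(\R/\Z)^3$ the order of $\chi(\alpha_\nu)$ is bounded or tends to infinity. The characters of the first kind form a finitely generated group $\Lambda$. We may therefore assume that $\chi(\alpha_\nu)=\chi(\alpha_1)$ for all $\chi\in\Lambda$.

The Fourier coefficient of $m_{\alpha_\nu}$ at $\chi$ is the average of the conjugates of the root of unity $\chi(\alpha_\nu)$. It is independent of $\nu$ if $\chi\in\Lambda$, and it tends to zero otherwise. So $m_{\alpha_\nu}$ converges weakly to the convolution of $m_{\alpha_1}$ with the Haar measure of $\Lambda^\perp$. The support of this limit contains that of $m_{\alpha_1}$, and hence meets $O$. As $O$ is open, $\liminf m_{\alpha_\nu}(O)>0$, a contradiction.
\end{proof}

\subsection{Homomorphisms}
A homomorphism $f:J_\l\to J_\mu$ has \emph{twist} $g\in U$ if $f\circ[\zeta^g]=[\zeta]\circ f$. In that case $f^*$ maps $L_{gn}(\mu)$ to $L_n(\l)$, and the Galois conjugates of $f$ also have twist $g$.

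\begin{lemma}\label{lem:twist}
The variety $J_\l$ has CM if and only if it has an endomorphism of twist $1$ that is not in $E$. This is the case if it has a proper nonzero $\Z[\zeta]$-stable abelian subvariety. If $\Hom(J_\l,J_\mu)\ne0$, then either both varieties have CM, or there is an isogeny $J_\l\to J_\mu$ of some twist.
\end{lemma}

\begin{proof}
The space $H_1(J_\l,\Q)$ has dimension two over $E$. The endomorphisms of twist $1$ span the commutant in $M_2(E)$ of the Mumford--Tate group, which is reductive. This commutant is larger than $E$ exactly when the group is commutative. A stable subvariety gives a nontrivial idempotent in the commutant.

The module $\Hom(J_\l,J_\mu)\otimes\Q$ over $E\otimes E=\prod_{g\in U}E$ is the direct sum of its parts of twist $g$. If a nonzero homomorphism of twist $g$ is not an isogeny, its connected kernel and its image are proper nonzero stable subvarieties.
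\end{proof}

\section{Correspondences and functional transcendence}\label{sec:functional}

In this section we assume $|S|>16$.

\subsection{Special curves}
Let $Z\subset Y\times Y$ be an irreducible complex curve dominating both factors. We call it \emph{$g$-special} if the projective local systems of $L_n(\l)$ and $L_{gn}(\mu)$ are isomorphic on its normalization. By Galois conjugation, this does not depend on $n$. It suffices to have an isomorphism on a finite cover of an open subset, because a Zariski dense subgroup of $\PGL_2$ has trivial centralizer.

Let $Z_g$ be the union of the $g$-special curves. The transpose of a $g$-special curve is $g^{-1}$-special, and the curves in the composite of a $g$-special and an $h$-special curve are $gh$-special. Hence
\[
\Delta=\{g\in U:Z_g\ne\emptyset\}
\]
is a group. By Lemma \ref{lem:twist}, every transformation curve is $g$-special for some $g$.

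\begin{lemma}\label{lem:hodge}
Let $Z$ be $g$-special. Then $gS=S$, and for $n\in S$ the isomorphism on $Z$ carries $V_{gn}(\mu)$ to $V_n(\l)$.

If $g$ is the twist of an isogeny between some two fibers, then $gS=S$, every $g$-special curve is a transformation curve, and $Z_g$ is stable under all automorphisms of $\C$.
\end{lemma}

\begin{proof}
The determinants have finite order, so on a finite cover of $Z$ the linear local systems $L_{gn}(\mu)$ and $L_n(\l)$ are isomorphic. The horizontal maps between them form a line. By the theorem of the fixed part \cite[\S4.1]{Deligne}, this line has a pure Hodge type $(e,-e)$. Only the types $(1,0)$ and $(0,1)$ occur in the $L_n$. Hence $e=0$ if $n\in S$, and also if $\dim V_n=\dim V_{gn}$. This proves the first assertion.

If $g$ is the twist of an isogeny, then $\dim V_n=\dim V_{gn}$ for all $n$. The horizontal maps of twist $g$ on rational cohomology then have type $(0,0)$. They form a line over $E$, so they give a generic isogeny. Conversely, a curve with a generic isogeny of twist $g$ is $g$-special. This description of $Z_g$ is invariant under automorphisms of $\C$.
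\end{proof}

\begin{prop}\label{prop:special}
Each $Z_g$ is a finite union of curves, and the fibers of its two projections have at most $6$ points. There is an absolute constant $B$ such that $|\Delta|\le B$.
\end{prop}

\begin{proof}
Choose $n,n'\in S$ with $D:=\Theta_n-\Theta_{n'}\ne0$. By the chain rule for the Schwarzian, the quadratic differential $D\,d\l^2$ depends only on the functions $w_n$ and $w_{n'}$, each up to M\"obius transformation, and not on the coordinate $\l$. Define $\tau$ locally by $d\tau^2=D\,d\l^2$, and put
\[
R_{n,n'}=\{w_n,\tau\}=\frac1D\Bigl(\Theta_n-\frac12\Bigl(\frac{D'}D\Bigr)'+\frac18\Bigl(\frac{D'}D\Bigr)^2\Bigr).
\]
By \eqref{eq:schwarz}, $D=A/\l^2(1-\l)^2$ for a polynomial $A$ of degree at most two. So $R_{n,n'}$ is a polynomial of degree at most $2\deg A+2$ divided by $A^3$, and it has degree at most $6$.

If $R_{n,n'}$ were constant, $w_n$ would be a M\"obius transform of $\tau$ or of some $e^{c\tau}$. Analytic continuation changes $\tau$ to $\pm\tau$ plus a constant. The monodromy would then preserve a point or a pair of points, which it does not. So $R_{n,n'}$ is not constant.

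By Lemma \ref{lem:hodge}, on a $g$-special curve the quadratic differentials for $(n,n')$ and $(gn,gn')$ agree, and
\[
R_{n,n'}(\l)=R_{gn,gn'}(\mu).
\]
This proves the first assertion.

Now take a point above $\mu=0$ on the smooth completion of a $g$-special curve, and compare the local monodromies of $L_1(\l)$ and $L_g(\mu)$. We find
\[
e'g(i+j)\equiv\pm es\pmod N,\qquad 1\le e,e'\le6,\quad s\in\{0,\ i+j,\ j+k,\ i+k\}.
\]
Hence $g(i+j)$ takes an absolutely bounded number of values modulo $N$. The same holds for $g(j+k)$ and $g(i+k)$, and these residues determine $2g$.
\end{proof}

\subsection{An Ax--Schanuel inequality}
Let $\xi\in Y(\C[[\eps]])$ and $n\in S$. Let $w(\xi,n)\in\PP^1(\C[[\eps]])$ be the position of $V_n$ in a horizontal frame of $\xi^*L_n$. It is well defined up to $\PGL_2(\C)$, and it is constant if $\xi$ is constant. If $\xi$ is not constant, we call $(\xi,n)$ a \emph{node}.

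Two nodes $(\xi,n)$ and $(\xi',n')$ are \emph{linked} if $(\xi,\xi')$ lies on $Z_{n'/n}$. This is an equivalence relation. By Lemma \ref{lem:hodge}, linked nodes have the same $w$ up to $\PGL_2(\C)$.

The next statement is a form of \cite[Theorem A]{BCFN}, whose method goes back to Ax \cite{Ax}. We repeat the argument because we need it for formal arcs.

\begin{prop}\label{prop:AS}
If $(\xi_1,n_1),\dots,(\xi_m,n_m)$ are pairwise unlinked nodes, $m\ge1$, then
\[
\trdeg_\C\C\bigl(\xi_1,\dots,\xi_m,\ w(\xi_1,n_1),\dots,w(\xi_m,n_m)\bigr)\ge m+1 .
\]
\end{prop}

\begin{proof}
Let $Y'$ be the smooth locus of the Zariski closure of $(\xi_1,\dots,\xi_m)$ in $Y^m$. The projective frames of the $m$ bundles form a flat principal bundle $\mathcal P$ on $Y'$ with group $G=\PGL_2^m$. Its monodromy is dense in each pair of factors. Indeed, this is clear for two algebraically independent coordinates. For two dependent coordinates it follows from Goursat's lemma, since the nodes are unlinked. As $\PGL_2$ is simple, the monodromy is dense in $G$.

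Horizontal frames give a point $\gamma\in\mathcal P(\C((\eps)))$. Let $X$ be its Zariski closure. Each frame has transcendence degree at most two over the field generated by its $\xi$ and its $w$. So it suffices to show that $\dim X>\dim G=3m$.

Suppose that $\dim X\le\dim G$. Let $\Omega$ be the connection form, with values in $\mathfrak g=\operatorname{Lie}G$, restricted to the smooth locus of $X$. The nonzero vector $d\gamma/d\eps$ lies in its kernel. Hence $\mathfrak h_z=\Omega(T_zX)$ is a proper subspace of $\mathfrak g$ for general $z$. The equation $d\Omega=-\frac12[\Omega,\Omega]$ shows that $\Omega$ is invariant under vector fields in its kernel. The rational map $z\mapsto\mathfrak h_z$ is therefore killed by $d\gamma/d\eps$. Since $\gamma$ is generic in $X$, this map has a constant value $\mathfrak h$. The same equation shows that $\mathfrak h$ is a Lie subalgebra.

Now $\mathfrak h$ lies in the Lie algebra of a proper algebraic subgroup $H$ of $G$. One can take its normalizer, unless $\mathfrak h$ is an ideal, in which case it is itself algebraic. The pull-back of $\mathcal P$ to $X$ has a tautological section, with connection form $\Omega$, so its monodromy lies in $H$. But $X$ dominates $Y'$, so this monodromy has finite index in a dense subgroup of $G$. This is a contradiction.
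\end{proof}

\subsection{A finiteness criterion}
Fix a prime $p$ and elements $c_1,\dots,c_5\in U$, not necessarily distinct. Put
\[
T=\{n\in U: c_an\in S\text{ for }a=1,\dots,5\}.
\]

\begin{defn}
A \emph{chart} is an affinoid space $\cT$ over $\C_p$ with five morphisms $\l_a:\cT\to\PP^1$ and, for each $n\in T$, a quintuple $\ell_n=(\ell_{n,1},\dots,\ell_{n,5})$ of line subbundles of a rank two bundle. We require the following. On every formal arc in $\cT$ at whose center all $\l_a$ lie in $Y$, the quintuple $\ell_n$ is projectively equivalent to
\[
\bigl(w(\l_1,c_1n),\dots,w(\l_5,c_5n)\bigr)
\]
for suitable choices of the five horizontal frames.
\end{defn}

We now prove the key result of this section.

\begin{prop}\label{prop:finite}
Suppose $|T|>675B$ and $gS=S$. Let $(\cT,\l_a,\ell_n)$ and $(\cT',\mu_a,\ell'_n)$ be charts. Let $\Sigma$ be a set of $\C_p$-points of $\cT\times\cT'$ on which each $\l_a$ is finite-to-one. Assume that at every point of $\Sigma$ all $\l_a,\mu_a$ lie in $Y$, that
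\begin{equation}\label{eq:unlinked}
(\l_a,\l_b)\notin Z_{c_b/c_a}\qquad\text{for }a\ne b,
\end{equation}
and that one of the following holds:
\begin{enumerate}
\item[(i)] for every $n\in T$, two of the lines of $\ell_n$ coincide;
\item[(ii)] $(\l_a,\mu_a)\notin Z_g$ for every $a$, and $\ell_n$ is projectively equivalent to $\ell'_{gn}$ for every $n\in T$.
\end{enumerate}
Then $\Sigma$ is finite.
\end{prop}

\begin{proof}
Suppose that $\Sigma$ is infinite. We may assume that the same alternative holds throughout $\Sigma$, and that the pattern of coincidences in each quintuple is constant on $\Sigma$.

Affinoid algebras are noetherian. So the Zariski closure of $\Sigma$ has an irreducible component $W$ in which $\Sigma\cap W$ is infinite and dense. No $\l_a$ is constant on $W$. Choose a point of $\Sigma$ that is smooth on $W$, and a formal arc in $W$ centered there on which no $\l_a$ is constant.

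Coincidences of lines and equalities of cross-ratios are given by analytic equations, so they hold on $W$. The inequalities in the hypotheses hold at the center of the arc. Hence \eqref{eq:unlinked} and the chosen alternative hold over $\C_p((\eps))$.

For $n\in T$, let $\mathcal N_n$ be the set of linkage classes of the nodes $(\l_a,c_an)$, and of the nodes $(\mu_a,gc_an)$ with $\mu_a$ not constant. Choose one node in each class, and a function $w$ for it. \emph{We claim that the functions attached to $\mathcal N_n$ are algebraically dependent.}

Suppose they are independent, and regard them as variables. In suitable frames $\ell_n=(u_1,\dots,u_5)$, where by \eqref{eq:unlinked} the $u_a$ are constant M\"obius transforms of five different variables. This excludes (i). In case (ii) write $\ell'_{gn}=(v_1,\dots,v_5)$ in the same way. Each $v_a$ is a constant, or a constant M\"obius transform of one variable. That variable is not the variable of $u_a$, because $(\l_a,\mu_a)\notin Z_g$.

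For each set $I$ of four indices, $(u_a)_{a\in I}$ and $(v_a)_{a\in I}$ have the same cross-ratio. The first cross-ratio involves all four of its variables. So the $v_a$ with $a\in I$ involve exactly the variables of the $u_a$ with $a\in I$. Intersecting over the four sets $I$ that contain a given index $a$, we see that $v_a$ involves the variable of $u_a$. This contradiction proves the claim.

If $\mathcal N_n$ meets $\mathcal N_{n'}$, then $n'/n\in g^{e}c_ac_b^{-1}\Delta$ for some $a,b$ and some $e\in\{0,\pm1\}$. For given $n$ this allows at most $75B$ values of $n'$. Since $|T|>9\cdot75B$, there are ten elements of $T$ whose sets $\mathcal N_n$ are pairwise disjoint.

Let $m$ be the total number of classes in these ten sets. By the claim, their functions $w$ generate a field of transcendence degree at most $m-10$. After adjoining the ten elements $\l_a,\mu_a$, the transcendence degree is at most $m$. This contradicts Proposition \ref{prop:AS}.
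\end{proof}

\section{$p$-adic periods of generalized Legendre curves}

Fix a prime $p\nmid N$. In this section we construct charts and show that isogenies preserve their quintuples.

\subsection{A semistable model}
Let $\cF$ be the projective Fermat curve $u^N+v^N=1$ over $\Z_p$, mapped to $\PP^1$ by $\l=u^N$. Its \emph{boundary} is the preimage of $\{0,1,\infty\}$. The line marked by $0,1,1/\l,\infty$ extends to a stable marked curve over $\cF$. Its nodes have local equations $ss'=t^N$, where $t\in\{u,v,1/u\}$ is a parameter along the boundary.

The function $x^i(1-x)^j(1-\l x)^k$ has order divisible by $N$ along each divisor above the boundary. As $p\nmid N$, Abhyankar's lemma shows that the normalization in our cyclic cover is a semistable curve over $\cF$. The primitive part of its Jacobian is a semi-abelian scheme $J$ over $\cF$, with an action of the group scheme $\mu_N$, which extends $J_\l$.

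The character group of the toric part of a fiber is a $\Z[\zeta]$-module. Hence each fiber is an abelian variety or a torus. The dual graph shows that tori occur exactly along the boundary components where the two colliding exponents have sum divisible by $N$. We call these components \emph{cusps}. For $P\in\cF(\Qbar_p)$ above $Y$, the fiber $J_P$ has good reduction if and only if $P$ does not reduce to a cusp.

\subsection{Good reduction}\label{ss:good}
We use the following results of Berthelot and Ogus \cite{BO,Ogus}. If $J_P$ has good reduction, then $H^1_{dR}(J_P)\otimes\C_p$ is identified with the crystalline cohomology of the reduction tensored with $\C_p$, compatibly with homomorphisms. If $P'$ has the same reduction as $P$, the resulting isomorphism $L_n(P')\to L_n(P)$ is parallel transport. It is given by the Taylor series of the connection, which converges on the whole residue disc.

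Let $\cU$ be an affine open of the formal completion of $\cF$ that contains no cusp, and let $\phi:\cU\to\cU$ be a lift of Frobenius over $\Z_p$. Relative Frobenius induces horizontal isomorphisms
\begin{equation}\label{eq:frob}
\phi^*L_n\longrightarrow L_{pn}
\end{equation}
on the rigid generic fiber $\cU_\eta$. The index changes because relative Frobenius intertwines $[\zeta]$ with $[\zeta^p]$.

\subsection{Cusps}\label{ss:cusps}
Near a cusp with parameter $t$, the scheme $J$ is totally degenerate over $W(\overline\F_p)[[t]]$. By \cite[Chapters II and III]{FC} it is the quotient of a split torus, with cocharacter group $\Lambda'$, by a period lattice
\[
q:\Lambda\longrightarrow\Lambda'\otimes W(\overline\F_p)[[t]][1/t]^\times .
\]
This description specializes to the uniformization of each $J_P$ in the residue disc. Both $\Lambda_\Q$ and $\Lambda'_\Q$ are lines over $E$, and $\ord_t q$ is an isomorphism between them. With the convention $\log p=0$, we may therefore write
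\[
(\ord_t q)^{-1}\circ\log q=\log t+h(t),
\]
where $h$ is analytic on $|t|<1$ with values in $E\otimes\C_p$. Let $z_n=\log t+h_n(t)$ be the component at $\zeta\mapsto\zeta^n$. In a horizontal frame, the Hodge filtration is the graph of $\log q$ \cite[III.9]{FC}. Thus $z_n$ is the position of $V_n$ in a horizontal frame of $L_n$.

Let $f:J_P\to J_Q$ be an isogeny of twist $g$, where $P$ and $Q$ reduce to cusps. Write $t',z'_n$ for the data at the second cusp. The isogeny identifies the rational period lattices and cocharacter spaces. It therefore identifies the endomorphisms $(\ord_p q)^{-1}\circ\log q$ at $P$ and at $Q$. This gives
\begin{equation}\label{eq:Linv}
\frac{z_n(P)}{\ord_p t(P)}=\frac{z'_{gn}(Q)}{\ord_p t'(Q)}\qquad\text{for all }n\in U .
\end{equation}

\subsection{Two kinds of charts}
Fix integers $\nu_1,\dots,\nu_5\ge0$ and a radius $r<1$ in $p^\Q$. Put $c_a=p^{-\nu_a}\in U$.

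\emph{Tube charts.} Let $\cU$ be a small formal affine open of $\cF$, with an \'etale coordinate $t$ whose zero locus is the set of cusps in $\cU$. We allow $\cU$ to contain cusps only when all $\nu_a$ are zero. Otherwise we fix a Frobenius lift $\phi$ on it. Put
\[
\cT=\{(P,s_1,\dots,s_5):P\in\cU_\eta,\ |s_a|\le r\}.
\]
Let $P_a$ be the point in the residue disc of $\phi^{\nu_a}(P)$ with
\[
t(P_a)=(1+s_a)\,t(\phi^{\nu_a}(P)),
\]
and put $\l_a=\l(P_a)$. Let $\ell_{n,a}$ be the image of $V_{c_an}(P_a)$ under
\begin{equation}\label{eq:iota}
\iota_a:\ L_{c_an}(P_a)\longrightarrow L_{c_an}(\phi^{\nu_a}(P))\longrightarrow L_n(P).
\end{equation}
The first map is parallel transport, and the second is an iterate of \eqref{eq:frob}.

At the cusps we use the logarithmic extension of $L_n$, which we may assume to be free on $\cU_\eta$. Parallel transport is the series
\[
\sum_{m\ge0}\binom{\nabla_{t\,d/dt}}{m}s_a^m .
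\]
Its coefficients are regular on $\cU_\eta$. Their supremum norms are attained outside the residue discs of the cusps, where the series converges by \S\ref{ss:good}. Hence it converges on all of $\cT$. The maps $\iota_a$ are horizontal, so $\cT$ is a chart.

\emph{Disc charts.} Let $\cT$ be the disc $|t|\le r$ around a cusp. Put $\l_a=\l$ for all $a$, and let $\ell_{n,a}$ be the point $h_{c_an}(t)$ of $\PP^1$. On an arc with $t\neq0$ at its center, translation by $\log t$ takes $\ell_n$ to $(z_{c_an})_a$. So $\cT$ is a chart.

\begin{lemma}\label{lem:invariance}
Let $P,Q\in\cF(\Qbar_p)$ lie above $Y$, and let $f:J_P\to J_Q$ have twist $g$, where $gS=S$. Let $\sigma_a\in\Gal(\Qbar_p/\Q_p)$ act on the residue field as the $p^{\nu_a}$th power. Consider points of tube charts above $P$ and $Q$ with $P_a=\sigma_aP$ and $Q_a=\sigma_aQ$, or else the points $P$ and $Q$ of disc charts.
\begin{enumerate}
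\item[(a)] If $f$ is an isogeny, then $\ell_n$ at $P$ is projectively equivalent to $\ell_{gn}$ at $Q$, for all $n\in T$.
\item[(b)] If $J_P$ has CM, then two of the lines of $\ell_n$ at $P$ coincide, for all $n\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the reduction is good. The reduction of $\sigma_af$ is the $p^{\nu_a}$-Frobenius twist of the reduction of $f$, and relative Frobenius is functorial. By \S\ref{ss:good},
\[
f^*\circ\iota_a=\iota_a\circ(\sigma_af)^* .
\]
The map $(\sigma_af)^*$ preserves holomorphic forms. So the single linear map $f^*:L_{gn}(Q)\to L_n(P)$ sends $\ell_{gn,a}$ into $\ell_{n,a}$ for all five $a$. This proves (a) for good reduction.

In (b) the reduction is good. Apply the preceding argument to an endomorphism of $J_P$ of twist $1$ that is not in $E$. It is not scalar on any $L_n$, so it preserves at most two lines there.

If $P$ and $Q$ reduce to cusps and the charts are discs, (a) follows from \eqref{eq:Linv}. If the charts are tubes, then all $\sigma_a$ lie in inertia. The function $z_n$ is analytic on the disc $|t/t(P)-1|\le r$, so $\ell_n$ is equivalent to $(z_n(\sigma_aP))_a$, and similarly at $Q$. Apply \eqref{eq:Linv} to the five isogenies $\sigma_af$. The denominators do not depend on $a$, and (a) follows.
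\end{proof}

\subsection{Deeply ramified points}
The following lemma will supply conjugates that lie in a tube of fixed radius.

\begin{lemma}\label{lem:sen}
Let $K/\Qur$ be an infinite Galois extension whose group $G$ is a $p$-adic Lie group. Then $K$ is an increasing union of finite Galois extensions $K_m/\Qur$ with the following property. For every $M$ there are $r<1$ and, for all large $m$, subgroups $\Gamma_m\subset\Gal(K_m/\Qur)$ such that
\begin{enumerate}
\item[(a)] $|\sigma z/z-1|\le r$ for all $\sigma\in\Gamma_m$ and $z\in K_m^\times$;
\item[(b)] every subgroup of $\Gamma_m$ of index at most $M$ contains $\Gal(K_m/K_{m-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G(0)$ be an open normal uniform pro-$p$ subgroup, let $G(m)$ be the group of its $p^m$th powers, and let $K_m$ be the fixed field of $G(m)$. Choose $b$ with $p^{b-1}\ge M$, and put $\Gamma_m=G(m-b)/G(m)$. A subgroup of index at most $M$ in this $p$-group contains all $p^{b-1}$th powers. This proves (b).

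Sen's theorem \cite{Sen} gives an integer $c\ge0$ such that the upper ramification groups satisfy $G^{m+c}\subset G(m)\subset G^{m-c}$ for large $m$. Put $H=G/G(m)$ and $e=m-b-c$. Then $\Gamma_m\subset H^e=H_{\psi(e)}$, where
\[
\psi(e)=\int_0^e[H:H^s]\,ds\ \ge\ [H:H^{e-1}]\ \ge\ [G:G(e-1-c)]=|H|\,p^{-(b+2c+1)\dim G}.
\]
The extension $K_m/\Qur$ is totally ramified of degree $|H|$. By the definition of the lower numbering \cite[Chapter IV]{Serre}, every $\sigma\in H_{\psi(e)}$ satisfies $\ord_p(\sigma z/z-1)\ge\psi(e)/|H|$. This proves (a).
\end{proof}

\section{Proof of Theorem \ref{thm:main} and remarks}

\subsection{Proof of Theorem \ref{thm:local}}
Let $\kappa=\lceil5/\delta\rceil$, with $\delta$ as in Lemma \ref{lem:density}, and put $M_0=675B\kappa^6$. Let $p$ have order greater than $M_0$ modulo $N$. Then $\varphi(N)>M_0$.

We first choose the powers of Frobenius. For $n\in U$, count the integers $0\le\nu<\kappa$ with $p^{-\nu}n\in S$. This number is at most $\kappa$, and its average over $n$ is at least $5$. So it is at least $5$ for at least $\varphi(N)/\kappa$ values of $n$. By the pigeonhole principle there are $0\le\nu_1<\dots<\nu_5<\kappa$ with
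\begin{equation}\label{eq:T}
\#\{n\in U:p^{-\nu_a}n\in S\text{ for all }a\}\ge\varphi(N)/\kappa^6>675B .
\end{equation}
In particular $|S|>675B$, and \S\ref{sec:functional} applies. Since $\Delta$ is a group of order at most $B$ and $p$ has order greater than $\kappa B$,
\begin{equation}\label{eq:Delta}
p^{\nu_a-\nu_b}\notin\Delta\qquad\text{for }a\ne b .
\end{equation}

Suppose that the theorem is false. By Lemmas \ref{lem:twist} and \ref{lem:hodge}, there are $g\in U$ with $gS=S$ and an infinite sequence of distinct pairs $(\l,\mu)\in Y(K)^2$, all of one of the following kinds:
\begin{enumerate}
\item[(i)] $g=1$, $\mu=\l$, and $J_\l$ has CM;
\item[(ii)] $(\l,\mu)\notin Z_g$, and there is an isogeny $J_\l\to J_\mu$ of twist $g$.
\end{enumerate}
In (ii) no Galois conjugate of $(\l,\mu)$ lies on $Z_g$, by Lemma \ref{lem:hodge}. We may interchange $\l$ and $\mu$ if we replace $g$ by $g^{-1}$, and we pass to subsequences freely.

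Lift $(\l,\mu)$ to points $(P,Q)$ of $\cF$, with $Q=P$ in (i). These points are defined over $K(p^{1/eN})$, where $e$ is the prime-to-$p$ part of the order of $\Gal(K/\Qur)$. This field satisfies the same hypothesis as $K$, and we replace $K$ by it. Write $K=\bigcup K_m$ as in Lemma \ref{lem:sen}, with $K_m=K$ if the extension is finite. The \emph{level} of $(P,Q)$ is the least $m$ such that both points are defined over $K_m$.

In each of the following three cases we construct an infinite set $\Sigma$ in a product of two charts.

\smallskip
\emph{Case 1: bounded level and good reduction.} We may assume that the values of $\l$ are distinct. Let $\sigma\in\Gal(\Qbar_p/\Q_p)$ lift Frobenius, and put $\sigma_a=\sigma^{\nu_a}$. Finitely many affine opens cover the complement of the cusps, so we may assume that $P$ stays in one of them and $Q$ stays in one of them.

The points $\sigma_aP$ and $\phi^{\nu_a}(P)$ have the same reduction, and they are defined over a fixed discretely valued field. The same holds for $Q$. Hence there is a fixed $r<1$ for which the conditions $P_a=\sigma_aP$ and $Q_a=\sigma_aQ$ define points of two fixed tube charts. We have $|T|>675B$ by \eqref{eq:T}. Condition \eqref{eq:unlinked} holds because $Z_{c_b/c_a}$ is empty by \eqref{eq:Delta}.

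\smallskip
\emph{Case 2: bounded level and bad reduction.} We may assume that the values of $\l$ are distinct, and that $P$ and $Q$ reduce to fixed cusps. They are defined over a fixed discretely valued field, so they lie in two fixed disc charts. We use the same $c_a$ as in Case 1. Again $|T|>675B$, and \eqref{eq:unlinked} holds.

\smallskip
\emph{Case 3: the level $m$ tends to infinity.} We may assume that $P$ is not defined over $K_{m-1}$, and then that the values of $\l$ are distinct. Apply Lemma \ref{lem:sen} with $M=25N^2$. By part (b), the orbit $\Gamma_mP$ has more than $25N^2$ points, so it gives more than $25$ values of $\l$. By Proposition \ref{prop:special}, each value is related by $Z_1$ to at most six values. We can therefore choose $\sigma_1,\dots,\sigma_5\in\Gamma_m$ with
\[
(\sigma_a\l,\sigma_b\l)\notin Z_1\qquad\text{for }a\ne b .
\]
Extend them to $\Qbar_p$. In this case we use tube charts with all five exponents equal to zero. Thus $c_a=1$, $T=S$, and \eqref{eq:unlinked} holds. Finitely many affine opens cover $\cF$, so we may assume that each of $P$ and $Q$ stays in one of them. By part (a) of the lemma, $P_a=\sigma_aP$ and $Q_a=\sigma_aQ$ define points of two tube charts of fixed radius.

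\smallskip
In all three cases $\l_a$ is a conjugate of $\l$ over $\Q_p$. Since the values of $\l$ are distinct, the resulting set $\Sigma$ is infinite and each $\l_a$ is finite-to-one on it. By Lemma \ref{lem:invariance}, pairs of kind (i) or (ii) satisfy the corresponding alternative of Proposition \ref{prop:finite}. That proposition says that $\Sigma$ is finite, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:main}}
The exponent of $(\Z/N\Z)^\times$ tends to infinity with $N$. Choose $N_0$ so that it exceeds $M_0$ for $N\ge N_0$. By Dirichlet's theorem there is then a prime $p$ as in Theorem \ref{thm:local}. As above $|S|>16$, so there are finitely many transformation curves by Proposition \ref{prop:special}.

The field $\Q_p$ has only finitely many extensions of degree at most $d$. Their compositum $L$ is a finite Galois extension of $\Q_p$, and $\Qd$ embeds in $L^{\mathrm{ab}}$. By local class field theory, $\Gal(L^{\mathrm{ab}}/\Qur)$ contains $\mathcal O_L^\times$ as an open subgroup. We conclude by applying Theorem \ref{thm:local} to $K=L^{\mathrm{ab}}$. \qed

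\subsection{A few remarks}
Some lower bound on $N$ is needed, since the arithmetic families have infinitely many transformation curves. We have not computed $N_0$, and the proof gives no bound for the heights of the exceptional pairs. The finiteness of the CM fibers is not new, as it follows from the Andr\'e--Oort conjecture for $\mathcal A_g$ \cite{Tsimerman}. We included it because the same argument gives it.

Theorem \ref{thm:local} also applies to the maximal extension of $\Q$ unramified at $p$. Moreover, Cases 1 and 2 use only a bound for the ramification index of $\Q_p(\l,\mu)$. So if Theorem \ref{thm:main} fails over $\Qbar$, then along any infinite sequence of counterexamples the ramification indices tend to infinity at all places above every prime allowed in Theorem \ref{thm:local}.

\section{Values of hypergeometric functions}\label{sec:values}

In this section $N\ge N_0$ and $d$ are fixed.

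\subsection{Classical hypergeometric functions}
Let
\[
F(\l)={}_2F_1\Bigl(\frac kN,\ \frac{N-i}N;\ \frac{2N-i-j}N;\ \l\Bigr).
\]
For non-arithmetic monodromy, the work of Wolfart \cite{Wolfart}, Cohen and W\"ustholz \cite{CW}, and Edixhoven and Yafaev \cite{EY} shows that $F(\l)$ is transcendental at all but finitely many algebraic $\l$. Pad\'e approximation gives linear independence over a number field for points close enough to the origin \cite{DHK}. We obtain linear independence over $\Qbar$, with no condition of proximity.

\begin{theorem}\label{thm:independent}
There is a finite set $\mathcal E$ with the following property. Let $\l_1,\dots,\l_m\in Y(\Qd)\setminus\mathcal E$, and suppose that no pair $(\l_s,\l_{s'})$ with $s\ne s'$ lies on a transformation curve. Then, for any choice of a branch of $F$ at each point, the numbers
\[
1,\quad F(\l_1),\ F'(\l_1),\quad\dots,\quad F(\l_m),\ F'(\l_m)
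\]
are linearly independent over $\Qbar$.
\end{theorem}

We use the analytic subgroup theorem in the following form.

\begin{theorem}[W\"ustholz \cite{Wu}, see \cite{HW}]\label{thm:wu}
Let $A$ be a semi-abelian variety over $\Qbar$. If $\gamma\in H_1(A,\Q)$ and $\omega\in H^1_{dR}(A/\Qbar)$ satisfy $\int_\gamma\omega=0$, then there is a connected algebraic subgroup $A'$ with $\gamma\in H_1(A',\Q)$ and $\omega|_{A'}=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:independent}]
Let $\mathcal E$ consist of the CM parameters in $\Qd$ and the coordinates of the exceptional pairs of Theorem \ref{thm:main}. Then no two of the $J_{\l_s}$ have a common simple factor. None of them has a CM factor, by Lemma \ref{lem:twist}, because the largest CM subvariety is $\Z[\zeta]$-stable.

Let $\beta=B(\frac{N-i}N,\frac{N-j}N)$ be the Beta value in Euler's integral for $F$. Up to a nonzero algebraic factor, $\beta$ is a period of a group $A_0$, which is a Fermat Jacobian if $i+j\ne N$ and is $\mathbb G_m$ otherwise. Up to such a factor, $\beta F(\l)$ and $\beta F'(\l)$ are the periods of $dx/y$ and of its derivative in $\l$ along a nonzero cycle of $J_\l$. These two classes form a basis of $L_1(\l)$, since the Wronskian of the hypergeometric equation has no zero on $Y$.

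Multiplying a linear relation by $\beta$, we obtain
\[
\sum_{s=0}^m\int_{\gamma_s}\omega_s=0\qquad\text{on }A_0\times J_{\l_1}\times\dots\times J_{\l_m},
\]
with $\omega_s\in L_1(\l_s)$ and $\gamma_s\ne0$ for $s\ge1$. No two factors have a simple constituent in common. So the subgroup given by Theorem \ref{thm:wu} is a product $\prod A'_s$, with $\gamma_s\in H_1(A'_s,\Q)$ and $\omega_s|_{A'_s}=0$.

For $s\ge1$ the class $\omega_s$ is an eigenvector of $[\zeta]^*$, so it vanishes on $\Z[\zeta]A'_s$. This subvariety is nonzero, and hence it is all of $J_{\l_s}$ by Lemma \ref{lem:twist}. Thus $\omega_s=0$ for $s\ge1$, and the relation is trivial.
\end{proof}

\subsection{Gaussian hypergeometric functions}
Let $L\subset\Qd$ be a number field containing $\zeta$. For a prime $\mathfrak q\nmid N$ of $L$ with residue field $\F_q$, let $\chi$ be the $N$th power residue symbol. For $\l\in Y(L)$, and all but finitely many $\mathfrak q$, put
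\[
F_{\mathfrak q}(\l)=\frac{\chi^j(-1)}q\sum_{x\in\F_q}\chi\bigl(x^i(1-x)^j(1-\l x)^k\bigr).
\]
This is Greene's function ${}_2F_1(\chi^{-k},\chi^i;\chi^{i+j};\l)_q$ \cite{Greene}.

\begin{corollary}\label{cor:greene}
Let $\l,\mu\in Y(L)$. Suppose that $F_{\mathfrak q}(\l)$ and $F_{\mathfrak q}(\mu)$ agree up to a root of unity for all but finitely many $\mathfrak q$. Then $(\l,\mu)$ lies on a transformation curve, or in a finite set that does not depend on $L$.
\end{corollary}

\begin{proof}
By the trace formula, $-q\chi^j(-1)F_{\mathfrak q}(\l)$ is the trace of Frobenius on a fixed eigenspace $\rho_\l$ of $[\zeta]$ in the $\ell$-adic cohomology of $J_\l$; compare \cite[\S3]{DFLST}. The values lie in $E$, so the hypothesis and Chebotarev's theorem give
\[
(\operatorname{tr}\rho_\l)^{2N}=(\operatorname{tr}\rho_\mu)^{2N}
\]
on the whole Galois group. Near the identity both traces are close to $2$, so they are equal on an open subgroup. Faltings' semisimplicity and isogeny theorems \cite{Faltings} now give $\Hom(J_\l,J_\mu)\ne0$, and Theorem \ref{thm:main} applies.
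\end{proof}

\section{Maximal triangle groups}\label{sec:triangle}

A hyperbolic triangle group is \emph{maximal} if no larger Fuchsian group contains it. Its three orders are then distinct. By Singerman's list \cite{Singerman}, a triangle group with distinct orders is maximal unless it has the form $(2,m,2m)$ or $(3,m,3m)$.

\begin{prop}
Let $N\ge N_0$. Suppose that for some $n\in S$ the exponent differences of $w_n$ are $1/e_1,1/e_2,1/e_3$, where $\Gamma=(e_1,e_2,e_3)$ is a maximal triangle group. Then the diagonal is the only transformation curve.
\end{prop}

\begin{proof}
The function $w_n$ is inverse to the uniformization $\pi$ of the $\l$-line by the upper half plane $\mathfrak H$. Each $\gamma$ in the commensurator of $\Gamma$ in $\mathrm{PSL}_2(\R)$ gives a branch $(\pi(z),\pi(\gamma z))$ of $Z_1$. By Proposition \ref{prop:special}, $\Gamma$ has index at most six in its commensurator. By maximality the two groups are equal.

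Let $Z$ be $g$-special. In suitable frames $w_{gn}(\mu)=w_n(\l)$ along $Z$, so the monodromy group $\Gamma'$ of $w_{gn}$ is commensurable with $\Gamma$. By the Riemann relations, $w_{gn}$ takes values in a $\Gamma'$-invariant disc. This disc meets $\mathfrak H$ and is invariant under $\Gamma\cap\Gamma'$, so it is $\mathfrak H$. Hence $\Gamma'\subset\Gamma$, and $\l=\pi(w_{gn}(\mu))$ is a single-valued function of $\mu$.

The same argument applies to the transpose of $Z$, so $Z$ is the graph of a M\"obius transformation. This transformation preserves the orders of the local projective monodromies. These orders are the same for $L_n$ and $L_{gn}$, and they are distinct. So the transformation fixes $0$, $1$ and $\infty$.
\end{proof}

Each finite $e_s$ divides $N$. Thus, for all but finitely many maximal triangle groups, the isogeny class of $J_\l$ determines $\l$ among the points of $Y(\Qd)$, with finitely many exceptions.

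\begin{example}
For the group $(2,3,m)$ with $m\ge7$, take
\[
F(\l)={}_2F_1\Bigl(\frac1{12}-\frac1{2m},\ \frac1{12}+\frac1{2m};\ \frac23;\ \l\Bigr).
\]
Here $1\in S$, and the exponent differences are $\frac13,\frac12,\frac1m$. Let $m\ge N_0$. By Theorem \ref{thm:independent}, the number $1$ and all the values $F(\l)$, $F'(\l)$ are linearly independent over $\Qbar$, as $\l$ runs over the algebraic numbers of degree at most $d$ outside a finite set. This includes the statement in the introduction. The same conclusion holds for the functions attached to the Hecke groups $(2,m,\infty)$ with $m\ge N_0$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Archinard} N. Archinard, \emph{Hypergeometric abelian varieties}, Canad. J. Math. 55 (2003), 897--932.

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983), 159--199.

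\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{Buium} A. Buium, \emph{Arithmetic differential equations}, Amer. Math. Soc., 2005.

\bibitem{BM} A. Buium and L. E. Miller, \emph{Purely arithmetic PDE's over a $p$-adic field I: $\delta$-characters and $\delta$-modular forms}, arXiv:2103.16627.

\bibitem{CW} P. B. Cohen and G. W\"ustholz, \emph{Application of the Andr\'e--Oort conjecture to some questions in transcendence}, in A panorama of number theory, Cambridge Univ. Press, 2002.

\bibitem{DHK} S. David, N. Hirata-Kohno and M. Kawashima, \emph{Generalized hypergeometric $G$-functions take linear independent values}, arXiv:2203.00207.

\bibitem{DFLST} A. Deines, J. G. Fuselier, L. Long, H. Swisher and F.-T. Tu, \emph{Generalized Legendre curves and quaternionic multiplication}, J. Number Theory 161 (2016), 175--203.

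\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{Dogra} N. Dogra, \emph{$p$-adic integrals and linearly dependent points on families of curves I}, arXiv:2206.04304.

\bibitem{DS} N. Dogra and A. Saha, \emph{Arithmetic jet spaces and the unramified Zilber--Pink conjecture for subvarieties of abelian varieties}, arXiv:2610.17325.

\bibitem{EY} B. Edixhoven and A. Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. 157 (2003), 621--645.

\bibitem{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Greene} J. Greene, \emph{Hypergeometric functions over finite fields}, Trans. Amer. Math. Soc. 301 (1987), 77--101.

\bibitem{HP} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012), 1--27.

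\bibitem{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Univ. Press, 2022.

\bibitem{LaV} E. Larson and D. Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu 13 (2014), 517--559.

\bibitem{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020), 893--999.

\bibitem{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{Ogus} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. 51 (1984), 765--850.

\bibitem{Orr1} M. Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. 705 (2015), 211--231.

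\bibitem{Orr2} M. Orr, \emph{Unlikely intersections with Hecke translates of a special subvariety}, J. Eur. Math. Soc. 23 (2021), 1--28.

\bibitem{Papas} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972), 44--50.

\bibitem{Serre} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem{Singerman} D. Singerman, \emph{Finitely maximal Fuchsian groups}, J. London Math. Soc. (2) 6 (1972), 29--38.

\bibitem{Tsimerman} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018), 379--390.

\bibitem{Wolfart} J. Wolfart, \emph{Werte hypergeometrischer Funktionen}, Invent. Math. 92 (1988), 187--216.

\bibitem{Wu} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.

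\end{thebibliography}

\end{document}
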